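\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\vs}{\vspace{4mm}}
\renewcommand{\labelenumi}{\roman{enumi})}
\begin{document}

\begin{center}
{\Large\sc Confluence of singularities and plane curves.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vs

\noindent {\bf 0. Introduction}\vs

In this paper we determine which irregular singularities can be produced by merging singular points of a linear differential system. Suppose that points $a_1(s),\dots,a_r(s)$ tend to the origin with a parameter $s$. At each of them let a formal connection $\cM_j$ of rank $n$ be given, whose exponential factors and exponents may tend to infinity as $s\to0$. We ask for the irregular types of all limits of systems $y'=A(t,s)y$ having these formal germs. The passage from Gauss' equation to Kummer's is the first example. A general necessary condition is P. Deligne's semicontinuity theorem: the sum over the singular points of rank plus irregularity cannot go up in the limit (\cite{De}; see \cite{An} for integrable families). In the other direction there are constructions. Unramified singularities have standard unfoldings (\cite{Os2}, \cite{In}, \cite{Hi2}), and confluences underlying the four-dimensional Painlev\'e-type equations are listed in \cite{KNS}. K. Hiroe asks in \cite[1.3]{Hi2} which equations arise from a given one by unfolding, and describes those occurring in the standard unfolding. We know of no earlier condition which is both necessary and sufficient.

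The answer is suggested by the stationary phase formula of R. Garc\'{\i}a L\'opez \cite{Ga} and of S. Bloch and H. Esnault \cite{BE}. In its explicit form \cite{Sa}, it says that the exponential factors $q$ of a holonomic module behave under Fourier transform as if $\eta=q'(t)$ were the branches of a curve in the $(t,\eta)$-plane (see also \cite{Hi1}, \cite{Ra} for this dictionary). The formula concerns a single module, and does not say what happens when its singular points collide. We prove that the dictionary governs collisions too. Each $\cM_j$ imposes explicit linear conditions on a plane curve of degree $n$ over the $t$-line (section 1). Our main theorem (section 3) states that {\it the irregular types of the limits of systems are exactly the irregular types of the limits of the curves satisfying these conditions}. There is no hypothesis on ramification, resonances or Jordan blocks, and the criterion is a finite computation in linear algebra. Moreover, every limit type is reached by scalar equations without apparent singularities.

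In section 4 we prescribe only the irregular types of the $\cM_j$, and we then find all the limit systems: whether a system is a limit depends only on its irregular type, and is tested on a single polynomial. (When the full formal germs are prescribed, we determine the irregular type of the limit, but not its formal monodromy.) In section 5 we deduce a semicontinuity theorem for a spectrum attached to irregular singularities. We also show that every deformation of a plane curve singularity comes from a confluence, and that no criterion in terms of discrete invariants can exist.

The characteristic polynomial of $A$ does not in general have the right polar parts, and we obtain our curves from characteristic $p$ instead (section 2). The tool is the $p$-determinant of M. Kontsevich \cite{Ko}, who related it to the behaviour of plane curves at infinity. Its surjectivity is used in \cite{KE}, and T. Mochizuki used $p$-curvature to control exponential factors in \cite{Mo}. What we add is that this map matches our linear conditions exactly, and an argument which removes the distortion $\lambda\mapsto\lambda-\lambda^{1/p}$ that it causes in the exponents.

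For the formal theory of differential equations we refer to \cite[Ch. 3]{PS}. We also use A. Robinson's theorem that the theory of algebraically closed, nontrivially valued fields of residue characteristic zero is complete and eliminates quantifiers (\cite{Ro}, \cite[2.1]{HHM}). In particular, a first order statement with parameters holds in such a field if and only if it holds in a given algebraically closed valued extension.\vs

\noindent {\bf 1. Formal germs as linear conditions}\vs

\noindent We begin by fixing some notation.
\begin{enumerate}
\item $F$ is an algebraically closed field of characteristic zero, $a\in F$ and $z=t-a$. We fix compatible roots of $z$, and $\ord$ is the valuation on Puiseux series with $\ord z=1$. A prime denotes the derivative $\partial=d/dt$. An {\it exponential factor} at $a$ is a finite linear combination $q$ of negative rational powers of $z$. Given $q$, we let $e=e(q)$ be the least positive integer with $q\in F((z^{1/e}))$, and we put $u=z^{1/e}$. An {\it irregular type} (briefly, a type) of rank $n$ is a multiset $\Theta=\{q_1,\dots,q_n\}$ of exponential factors, stable under Galois conjugation.

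\item By the Levelt--Turrittin theorem, a formal connection $\cM$ over $F((z))$ has a basis of solutions with entries in spaces $\exp(q)z^{\lambda}F((u))[\log z]$. The factors $q$ which occur form its type. The connection is determined by the sizes of the Jordan blocks of $d/d\log z$ on the solutions of this form, for each $q$ up to conjugation and each $\lambda\in F/\frac1e\mathbb Z$.

\item The letter $X$ stands either for $\partial$ or for a commuting variable $\eta$; we speak of {\it operators} in the first case and of {\it polynomials} in the second. A monic $P$ of degree $n$ in $X$, with coefficients in $F((z))$, has type $\Theta$ if it factors over the Puiseux series as
\[
P=(X-\alpha_1)\cdots(X-\alpha_n),\qquad \ord(\alpha_i-q_i')\geqslant-1. \tag{1.1}
\]
For an operator this is the type of the connection it defines, and there is such a factorization for every ordering of the $q_i$.

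\item Given $q$, put $\theta=z(X-q')$. An operator or polynomial $P$ with Puiseux coefficients is uniquely a series of terms $z^xb(\theta)$. The term with least $x$ is its {\it initial term at $q$}, and we put $\ord_qP=x$. This order is additive, since $\theta z^x=z^x(\theta+x)$ for operators. If $P$ has coefficients in $F((z))$ we write
\[
P=z^{\ord_qP}\sum_{k\geqslant0}u^k\,b_{q,k}(\theta). \tag{1.2}
\]
\end{enumerate}

The next definition is a ramified version of the generalized Riemann schemes of T. Oshima (\cite{Os1}, \cite{Os2}), together with its commutative counterpart.\vs

\noindent {\it Definition:} A {\it scheme} of rank $n$ at $a$ is a finite family $\Sigma$ of triples $(q_\alpha,\lambda_\alpha,m_\alpha)$, where the $q_\alpha$ are exponential factors, $\lambda_\alpha\in F$, and the $m_\alpha$ are positive integers with $\sum e(q_\alpha)m_\alpha=n$. We require that factors $q_\alpha$ which are conjugate be equal. The $\lambda_\alpha$ are the {\it exponents}. The type of $\Sigma$ is obtained by taking, for each $\alpha$, every conjugate of $q_\alpha$ exactly $m_\alpha$ times. A monic $P$ {\it has scheme $\Sigma$} if it has this type and if, for each $q$ among the $q_\alpha$ and each $k\geqslant0$, the polynomial $b_{q,k}$ is divisible by
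\[
B_{q,k}(\theta)=\prod_{q_\alpha=q}\ \ \prod_{0\leqslant i<m_\alpha-k}\Big(\theta-\lambda_\alpha-\hbar\,\frac ie\Big),
\]
where $\hbar=1$ for operators and $\hbar=0$ for polynomials.\vs

When the pairs $(q_\alpha,\lambda_\alpha)$ are distinct, a polynomial has scheme $\Sigma$ if and only if, for each $\alpha$, it has $m_\alpha$ roots of the form $q_\alpha'+\lambda_\alpha/z+O(u/z)$.

To a formal connection $\cM$ we attach a scheme $\Sigma(\cM)$ as follows. Choose a representative $(q,\lambda)$ of each class occurring in ii). Let $l_0\geqslant l_1\geqslant\dots$ be the sizes of its Jordan blocks, and let $m_1,m_2,\dots$ be the dual partition, so that $l_j=\#\{i: m_i>j\}$. Take all the triples $(q,\lambda,m_i)$.\vs

\noindent {\bf Proposition 1:} {\it The following hold for operators and, in a) and b), also for polynomials.
\begin{itemize}
\item[a)] The monic $P$ of type $\Theta$ form a nonempty affine space. Their coefficients have poles of bounded order, and the space is stable under changes of sufficiently high order in the non-leading coefficients.
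\item[b)] Let $\Sigma$ be a scheme of type $\Theta$. Whatever its exponents, the condition of having scheme $\Sigma$ is given on this space by $\sum m_\alpha(m_\alpha+1)/2$ affine equations with independent linear parts.
\item[c)] Every operator with scheme $\Sigma(\cM)$ defines a connection isomorphic to $\cM$.
\end{itemize}}

\noindent {\it Proof:} a) Let $q$ be any exponential factor and $n_q\geqslant0$ its multiplicity in $\Theta$. The initial term at $q$ of $X-\alpha_i=z^{-1}\theta+q'-\alpha_i$ is $z^{-1}(\theta+\mathrm{const})$ if $q_i=q$, and it is the leading monomial of $q'-q_i'$ otherwise. By (1.1), the initial term of $P$ is therefore
\[
z^{w_q}\big(\gamma_q\theta^{n_q}+\mbox{terms of lower degree}\big), \tag{1.3}
\]
where $\gamma_qz^{w_q}$ is the leading monomial of $z^{-n_q}\prod_{q_i\neq q}(q'-q_i')$ and depends only on $\Theta$. In particular, the multiplicity of $q$ in the type of any $P$ is $\deg b_{q,0}$. So the conditions (1.3), for $q\in\Theta$, characterize the type $\Theta$. They are affine and have the stated properties. There are polynomials of every type, and there are operators of every type by the cyclic vector lemma.

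b) The equations say that the class of $(b_{q,k})$ in $\bigoplus_{q,k}F[\theta]/(B_{q,k})$ vanishes, and this space has the stated dimension. We must show that the linear part of $P\mapsto(b_{q,k})$ maps onto it. Fix $q$, $k$ and a nonzero $\beta\in F[\theta]$ of degree $<n_q$. Write $P=P_1P_2$, where $P_2$ collects the factors in (1.1) with $q_i=q$, and put
\[
Q_1=P_1\,z^{-n_q}u^k\beta(\theta).
\]
It has degree $<n$ in $X$, and its initial term at $q$ is $\gamma_qz^{w_q}u^k\beta(\theta)$. If $\tilde q\neq q$, then $\ord_{\tilde q}\theta<0$ and $\ord_{\tilde q}P_2=\ord_{\tilde q}(z^{-n_q}\theta^{n_q})$, whence $\ord_{\tilde q}Q_1>w_{\tilde q}+k/e$. Let $Q$ be the sum of the Galois conjugates of $Q_1$. The automorphisms which fix $q$ also fix $u$ and $z^{w_q}$. Hence adding $Q$ to $P$ preserves the type, changes $b_{q,k}$ by a nonzero multiple of $\beta$, and changes no other component $b_{\tilde q,l}$ with $l/e(\tilde q)\leqslant k/e$. Since $\deg B_{q,k}\leqslant n_q$, surjectivity follows by triangularity.

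c) Fix $(q,\lambda)$ and put $\epsilon=d/d\log z$. By (1.2), a series $\exp(q)z^\lambda\sum_iu^iy_i$ with $y_i\in F[\log z]$ is a solution if and only if
\[
\sum_{i\leqslant j}b_{q,j-i}\Big(\lambda+\frac ie+\epsilon\Big)\,y_i=0\qquad\mbox{for all }j.
\]
We have $b_{q,0}=\gamma_qB_{q,0}$. It does not vanish at $\lambda+j/e$ for $j<0$, so $y_j=0$ for $j<0$. For $j\geqslant0$ it vanishes there to order exactly $l_j$, while $b_{q,j-i}$ vanishes at $\lambda+i/e$ to order at least $l_j$ for $0\leqslant i<j$. Thus the $j$-th equation reads $\epsilon^{l_j}(y_j+\sum_{i<j}c_{ji}y_i)=0$, with $c_{ji}\in F[[\epsilon]]$. The space of these solutions is then isomorphic to $\bigoplus_j\ker\epsilon^{l_j}$ as an $F[\epsilon]$-module, and we conclude by ii). $\Box$\vs

We record another way of reading off multiplicities. Write $P=\sum c_i(X-q')^i$. Then $\deg b_{q,0}$ is the largest $i$ for which $\ord c_i-i$ is minimal. So the multiplicity of $q$ in the type of $P$ is determined by the function
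\[
\rho\longmapsto\min_i\,(\ord c_i-i\rho),\qquad \rho\in\mathbb Q,\ \rho\geqslant1. \tag{1.4}
\]

\vs\noindent {\bf 2. The norm of a differential operator}\vs

Let $E_p$ be an algebraically closed field of characteristic $p>2$. Let $\cK$ be one of the fields $E_p(t)$, $E_p(u)$, $E_p((u))$, where $u^e=z=t-a$ and $p\nmid e$. The domain $\cK\langle\partial\rangle$ is free of rank $p^2$ over its centre $\cK^p[\partial^p]$, so its ring of fractions is a division algebra of degree $p$. This algebra is split by the action $\tau$ on $\cK[\eta][x]/(x^p)$ given by
\[
\tau(c)=\sum_{i<p}c^{(i)}\frac{x^i}{i!}\quad(c\in\cK),\qquad\tau(\partial)=\eta+\frac d{dx}.
\]
Identifying $\partial^p$ with $\eta^p$, the reduced norm is $\Nrd L=\det\tau(L)\in\cK^p[\eta^p]$ (cf. \cite[3.2]{Ko}). We define $\nu(L)\in\cK[\eta]$ by $\nu(L)^p=\Nrd L$. The map $\nu$ is multiplicative, preserves degree and leading coefficient, and is compatible with extension of $\cK$. For $\lambda\in E_p$ put
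\[
\lambda^\sharp=\lambda-\lambda^{1/p}.
\]

\noindent {\bf Lemma:} {\it
\begin{itemize}
\item[a)] $\Nrd$ is a finite, flat and surjective morphism, defined over $\mathbb F_p$, from the space of operators $\sum_{i\leqslant d,\,j\leqslant n}c_{ij}t^i\partial^j$ to the space of polynomials of bidegree at most $(d,n)$ in $t^p,\eta^p$.
\item[b)] If the monic operator $L$ is obtained from a system $y'=Ay$ by choosing a cyclic vector, then $\nu(L)^p=\det\tau(\partial-A)$. So $\nu(L)$ does not depend on this choice, and it has poles only where $A$ has.
\item[c)] Let $w$ be a $\mathbb Q$-valued valuation on $\cK$, and let $\delta\in\mathbb Q$ satisfy $w(c')\geqslant w(c)+\delta$ for all $c$. For $q\in\cK$ put $V(\sum c_i(X-q')^i)=\min(w(c_i)+i\delta)$. Then $V(\nu(L))=V(L)$.
\item[d)] Let $\theta=z(X-q')$ and $L=u^{l}\sum_{k\geqslant0}u^kb_k(\theta)$. Assume that $b_k$ is divisible by $\prod_{0\leqslant i<m-k}(\theta-\lambda-i/e)$ for $k<m$. Then $\nu(L)=u^l\sum_{k\geqslant0}u^k\beta_k(\theta)$, where $\beta_k$ is divisible by $(\theta-\lambda^\sharp)^{m-k}$ for $k<m$.
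\end{itemize}}

\noindent {\it Proof:} a) The bound on the bidegree is clear from the determinant. The two spaces have the same dimension, and the map is given by forms of degree $p$ whose only common zero is the origin. Such a map is finite, flat and surjective.

b) In $M_n(\cK\langle\partial\rangle)$ the matrix $\partial-A$ is conjugate to $\partial-C$, where $C$ is the companion matrix of $L$. Elementary operations and changes of sign take $\partial-C$ to $\mathrm{diag}(1,\dots,1,L)$. So the two determinants agree up to sign, and both are monic in $\eta$.

c) On operators $V$ is a valuation. Indeed, Leibniz' rule gives $V(L_1L_2)\geqslant V(L_1)+V(L_2)$. If $i,j$ are the largest indices at which $V(L_1),V(L_2)$ are attained, the coefficient of $(\partial-q')^{i+j}$ gives equality. By Wedderburn's factorization theorem \cite[16.9]{La}, $\Nrd L$ is a product of $p$ conjugates of $L$ in the division algebra, so $V(\Nrd L)=pV(L)$. Jacobson's formula and $q^{(p)}=0$ give $(\partial-q')^p=\partial^p-q'^p$. So if $\nu(L)=\sum d_i(\eta-q')^i$, then $\Nrd L=\sum d_i^p(\partial-q')^{pi}$, and $V(\Nrd L)=pV(\nu(L))$.

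d) Put $D=u^{-1}(\theta-\lambda)$. Then $[D,u]=1/e$ and $u^jD^j=\prod_{0\leqslant i<j}(\theta-\lambda-i/e)$. The hypothesis implies that $u^{-l-m}L$ lies in $E_p[[u]]\langle D\rangle$. This ring is finite over its centre $E_p[[u^p]][D^p]$, which is normal, so the reduced norm of $u^{-l-m}L$ lies in that centre. Now
\[
u^pD^p=(\theta-\lambda)^p-(\theta-\lambda)=z^p(\partial-q')^p-(\lambda^\sharp)^p.
\]
Taking $p$-th roots, $\nu(L)\in u^{l+m}E_p[[u]][(\theta-\lambda^\sharp)/u]$, which is the claim. $\Box$\vs

From now on $E_p$ is an algebraic closure of $\mathbb F_p((s))$ with its $s$-adic valuation, and $(E^*,v^*)$ is the ultraproduct of the $E_p$ for a nonprincipal ultrafilter. It is an algebraically closed valued field of residue characteristic zero, whose value group we denote by $\Gamma$. The words ``almost all $p$'' refer to the ultrafilter. The maps $\lambda\mapsto\lambda^{1/p}$ and $\lambda\mapsto\lambda^\sharp$ are defined on $E^*$ componentwise. The second one is additive and surjective, and it kills $\mathbb Z$. Since the bounds in part a) of the lemma do not depend on $p$, we also get a map
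\[
\nu:E^*(t)\langle\partial\rangle\longrightarrow E^*(t)[\eta].
\]

Fix distinct points $a_1,\dots,a_r\in E^*$ and schemes of rank $n$ at them, and let the vector $\lambda$ of all their exponents vary. Fix a polynomial $g\neq0$ vanishing to sufficiently high order at the $a_j$, and then a sufficiently large integer $d$. We denote by $V_\lambda$ (respectively, $W_\lambda$) the set of monic operators (respectively, polynomials) with coefficients in $g^{-1}E^*[t]_{\leqslant d}$ which have these schemes, with exponents $\lambda$.\vs

\noindent {\bf Proposition 2:} {\it a) A monic operator $L$ and the polynomial $\nu(L)$ have the same type at every point of $E^*$.

b) For every $\lambda$ we have $\nu(V_\lambda)=W_{\lambda^\sharp}$.}\vs

\noindent {\it Proof:} a) Part c) of the lemma, with $w=\ord$ and $\delta=-\rho$, shows that $L$ and $\nu(L)$ have the same functions (1.4).

b) Let $V$ and $W$ be the affine spaces defined like $V_\lambda$ and $W_\lambda$, but prescribing only the types. By proposition 1 and the Chinese remainder theorem, $V_\lambda\subset V$ and $W_\lambda\subset W$ are cut out, for every $\lambda$, by the same number of affine equations with independent linear parts. Their coefficients are polynomials in $\lambda$. All these spaces are given by finitely many equations, so they are ultraproducts of affine spaces over the $E_p$, which we denote by the same letters. By \L o\'s' theorem, for almost all $p$ the equations are independent for every $\lambda$ and, by a), $V=\nu^{-1}(W)$ inside the space of monic operators with coefficients in $g^{-1}E_p[t]_{\leqslant d}$. It suffices to prove b) for such a prime.

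We have $\nu(gL)=g\nu(L)$. So by part a) of the lemma, $\nu:V\to W$ followed by the Frobenius of $W$ is a finite surjective morphism. Hence $\dim V=\dim W$, and all the spaces $V_\lambda$, $W_\mu$ have the same dimension.

The pairs $(\lambda,L)$ with $L\in V_\lambda$ form an affine bundle over the space of exponents, hence an irreducible variety. On it the condition $\nu(L)\in W_{\lambda^\sharp}$ is closed, as one sees by raising its equations to the $p$-th power. By part d) of the lemma, it holds whenever the components of $\lambda^\sharp$ are distinct. Therefore it always holds. By finiteness, $\nu(V_\lambda)$ is then a closed subset of full dimension of the affine space $W_{\lambda^\sharp}$, so the two are equal. $\Box$\vs

Taking $r=1$ and suitable $g$ and $d$, we see in particular that if any monic $L$ has a given scheme at a point, then $\nu(L)$ has there the same scheme with $\lambda$ replaced by $\lambda^\sharp$.

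We will need to reduce operators with respect to a valuation coarser than $v^*$. Let $\Delta\neq\Gamma$ be a convex subgroup, let $v_\Delta$ be the induced valuation with values in $\Gamma/\Delta$, and let $R_\Delta$ be its ring. An operator or polynomial over $E^*(t)$ is {\it integral} if its coefficients are integral for the Gauss extension of $v_\Delta$. The map $\nu$ need not commute with reduction for $v_\Delta$, but the following is enough.\vs

\noindent {\bf Proposition 3:} {\it A monic operator $L$ is integral if and only if $\nu(L)$ is. In that case their reductions have the same type at $t=0$.}\vs

\noindent {\it Proof:} For $\gamma\geqslant0$ in $\Gamma$, let $w_\gamma$ be the valuation on $E^*(t^{1/e})$ given by $w_\gamma(\sum x_it^i)=\min(v^*(x_i)+i\gamma)$. It is an ultraproduct of valuations with $w_\gamma(c')\geqslant w_\gamma(c)-\gamma$. Let $q$ be an exponential factor at $0$ with coefficients in $R_\Delta$, and write $L=\sum c_i(\partial-q')^i$, $\nu(L)=\sum d_i(\eta-q')^i$. Part c) of the lemma gives, for rational $\rho\geqslant1$,
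\[
\min_i\,(w_\gamma(c_i)-i\rho\gamma)=\min_i\,(w_\gamma(d_i)-i\rho\gamma). \tag{2.1}
\]
The case $\gamma=0$, $q=0$ proves the first assertion.

Assume $L$ is integral. Each $c$ among the $c_i,d_i$ is a quotient of polynomials in $t^{1/e}$ over $R_\Delta$, the denominator having nonzero reduction. Fix an integer $C$, and take $\gamma$ with positive and sufficiently small image in the divisible group $\Gamma/\Delta$. Modulo $\Delta$ we then have $w_\gamma(c)=\gamma\ord\bar c$ if the reduction $\bar c$ is nonzero, and $w_\gamma(c)>C\gamma$ otherwise. For $C$ large, (2.1) becomes $\min(\ord\bar c_i-i\rho)=\min(\ord\bar d_i-i\rho)$. So the two reductions have the same function (1.4) at $\bar q$, and $\bar q$ is arbitrary. $\Box$\vs

\noindent {\bf 3. The confluence theorem}\vs

Let $E$ be an algebraically closed field with a nontrivial real valuation, with valuation ring $R$, maximal ideal $\mathfrak m$, and residue field $K$ of characteristic zero. Let $a_1,\dots,a_r\in\mathfrak m$ be distinct, $r\geqslant1$, and put
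\[
h=\prod_j(t-a_j),\qquad\cO=R[t,h^{-1}].
\]
Reduction modulo $\mathfrak m$ maps $\cO$ onto $K[t,t^{-1}]$. We denote it by a bar and call it the {\it limit}.

The main example is the field $E$ of convergent complex Puiseux series in $s$, where the limit is the value at $s=0$. This covers all analytic families of systems, meromorphic near $t=s=0$ and without poles along $s=0$. Indeed, after a ramification in $s$ the matrix is $h^{-N}B(t,s)$ with $B$ holomorphic. Replacing $B$ by its remainder under Weierstrass division by a high power of $h$ changes neither the formal germs at the $a_j$ nor that of the limit.\vs

\noindent {\bf Theorem 1} (confluence): {\it Let $\Sigma_j$ be a scheme of rank $n$ over $E$ at $a_j$ $(1\leqslant j\leqslant r)$, and let $\Theta_0$ be an irregular type of rank $n$ over $K$ at $0$. The following are equivalent:
\begin{enumerate}
\item There is a monic polynomial $f\in\cO[\eta]$, with scheme $\Sigma_j$ at $a_j$ for all $j$, whose limit has type $\Theta_0$.
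\item There is a monic operator $L\in\cO\langle\partial\rangle$, with scheme $\Sigma_j$ at $a_j$ for all $j$, whose limit has type $\Theta_0$.
\end{enumerate}
These conditions depend on the exponents only modulo $R$. If $\Sigma_j=\Sigma(\cM_j)$ for formal connections $\cM_j$ over $E((t-a_j))$, they are also equivalent to:
\begin{enumerate}
\item[iii)] There is a system $y'=Ay$, $A\in M_n(\cO)$, with formal germ $\cM_j$ at $a_j$ for all $j$, whose limit $y'=\bar Ay$ has type $\Theta_0$.
\end{enumerate}}

\noindent {\it Proof:} The implication from ii) to iii) follows from proposition 1 c), taking the companion matrix. We prove the rest in four steps.\vs

\noindent {\bf Step 1:} {\it Change of base field.} Let $E_0\subset E$ be a countable, algebraically closed, nontrivially valued subfield which contains the $a_j$, the coefficients and exponents of the $\Sigma_j$, and lifts of the coefficients of $\Theta_0$. We may include in it any further finite set of elements. The field $E^*$ is $\aleph_1$-saturated, so by Robinson's theorem $E_0$ embeds in it as a valued field. Let
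\[
\Delta=\{\gamma\in\Gamma:\ |\gamma|<v^*(x)\mbox{ for all }x\in\mathfrak m\cap E_0\}.
\]
This is a convex subgroup meeting $v^*(E_0^\times)$ trivially. Hence $(E^*,v_\Delta)$ is also a valued extension of $E_0$. Since the value group of $E_0$ is archimedean,
\[
v^*(x^{1/p})=v^*(x)/p\in\Delta\qquad\mbox{for all }x\in E_0^\times. \tag{3.1}
\]
If we require the coefficients to lie in $h^{-N}R[t]_{\leqslant d}$, then by proposition 1 conditions i) and ii) become first order statements with parameters in $E_0$. So, for each $N$ and $d$, either of them holds over $E$ if and only if it holds over $(E^*,v_\Delta)$.

We work over this last field, with $g=h^N$ and with $N$, $d$ large. Let $\mathcal X$ (respectively, $\mathcal Y$) be the set of vectors of exponents $\lambda$ such that $V_\lambda$ (respectively, $W_\lambda$) contains an integral element whose reduction has type $\Theta_0$. Both sets are definable in $(E^*,v_\Delta)$. By propositions 2 and 3,
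\[
\lambda\in\mathcal X\iff\lambda^\sharp\in\mathcal Y. \tag{3.2}
\]

\noindent {\bf Step 2:} {\it $\mathcal X$ is invariant under translation by vectors with entries in $R_\Delta$.} By (3.2) it is invariant under translation by integer vectors. Varying one coordinate at a time, it suffices to show that a definable set $Z\subset R_\Delta$ with $Z+1=Z$ is either empty or all of $R_\Delta$. By elimination of quantifiers, $Z$ is a boolean combination of sets $\{y:v_\Delta(P(y))\leqslant v_\Delta(Q(y))\}$, with $P$ and $Q$ polynomials. A polynomial has constant valuation on $R_\Delta$ outside finitely many residue classes. So, outside finitely many residue classes, either all points belong to $Z$ or none does. As the residue characteristic is zero, any point can be moved out of these classes by adding an integer.\vs

\noindent {\bf Step 3:} {\it If $\lambda$ has entries in $E_0$, then $\lambda\in\mathcal X$ if and only if $\lambda\in\mathcal Y$.} Choose a vector $y$ with $y^\sharp=\lambda^{1/p}$, so that $(\lambda+y)^\sharp=\lambda$. If an entry $y_\alpha$ has $v^*(y_\alpha)<0$, then $v^*(y_\alpha)=v^*(y_\alpha^\sharp)$, which lies in $\Delta$ by (3.1). So $y$ has entries in $R_\Delta$, and step 2 and (3.2) give
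\[
\lambda\in\mathcal X\iff\lambda+y\in\mathcal X\iff\lambda\in\mathcal Y.
\]
This proves that i) and ii) are equivalent. By step 2, they depend on the exponents only modulo $R$.\vs

\noindent {\bf Step 4:} {\it iii) implies ii).} Choose a cyclic vector for $\bar A$ with polynomial entries, and lift it to $R[t]$. The lift is cyclic for $A$. It gives a monic operator $L_0$ over $E(t)$ which is integral and whose reduction has type $\Theta_0$. Next, by proposition 1, for each $j$ there is a cyclic vector over $E((t-a_j))$ whose operator has scheme $\Sigma_j$. The operator depends continuously on the vector, and having scheme $\Sigma_j$ is an open condition for the $(t-a_j)$-adic topology. So some cyclic vector with polynomial entries gives an operator $L_j$ with scheme $\Sigma_j$ at $a_j$. We include in $E_0$ the coefficients of $A$ and of all these vectors.

By part b) of the lemma, $\nu(L_0),\nu(L_1),\dots,\nu(L_r)$ are one and the same polynomial $f$, whose coefficients have poles only at the $a_j$. Let $\lambda$ be the vector of exponents of the $\Sigma_j$. Proposition 2, applied to each $L_j$, shows that $f\in W_{\lambda^\sharp}$ for $N$ and $d$ large. Proposition 3, applied to $L_0$, shows that $f$ is integral with reduction of type $\Theta_0$. Thus $\lambda^\sharp\in\mathcal Y$, and $\lambda\in\mathcal X$ by (3.2). $\Box$\vs

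\noindent {\it Remarks:} i) Condition i) is decided by linear algebra. Write $f=\eta^n+h^{-N}\sum_{i<n}c_i\eta^i$. The schemes impose affine equations on the classes of the $c_i$ modulo a power of $h$, that is, on a point of a free $R$-module of finite rank. The solutions, if there are any, form a translate of a direct summand, found by Gaussian elimination. Their limits form an affine space over $K$, on which having type $\Theta_0$ is again an affine condition.\vspace{2mm}

ii) Take $n=2$ and regular singular points $0$ and $s$, with exponents $\pm\lambda_1$ and $\pm\lambda_2$. The curves are $\eta^2+b(t)\eta=c(t)/h^2$, with $b,c$ polynomials, $c(0)=s^2\lambda_1^2$ and $c(s)=s^2\lambda_2^2$. A limit exists if and only if $c_0=s^2\lambda_1^2$ and $c_1=s(\lambda_2^2-\lambda_1^2)$ lie in $R$, and its type is that of $t^4\eta^2=\bar c_0+\bar c_1t$. We recover the classical confluences of slope $1$ (if $\bar c_0\neq0$) and of slope $1/2$ (if $\bar c_0=0\neq\bar c_1$).\vspace{2mm}

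iii) Multiplying all the $q_\alpha$ and $\lambda_\alpha$ by a unit $c$ of $R$ multiplies the possible limit types by $\bar c$. For curves this is the substitution $\eta\mapsto\eta/c$, which has no counterpart for operators.\vs

\noindent {\bf 4. The unfoldings of a given system}\vs

We keep the notation of section 3, but we now prescribe only a type $\Theta_j$ of rank $n$ at each $a_j$. A system, monic operator or monic polynomial over $\cO$ will be called {\it admissible} if it has these types. The next proposition does not use that the valuation is real.\vs

\noindent {\bf Proposition 4:} {\it If some admissible polynomial has a limit of type $\Theta_0$, then every monic polynomial of type $\Theta_0$ over $K[t,t^{-1}]$ is the limit of an admissible polynomial.}\vs

\noindent {\it Proof:} Let $f$ be admissible, with $\bar f$ of type $\Theta_0$. Replace it by
\[
f+\sum_{k=1}^nc_k\,(h'/h)^k\,\partial_\eta^kf,\qquad c_k\in\mathbb Q.
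\]
This changes each polynomial $b=b_{q,0}$ of (1.2) into $b+\sum c_k\,d^kb/d\theta^k$ at the points $a_j$, and into $b+\sum c_kr^k\,d^kb/d\theta^k$ for the limit. The types are preserved, and for general $c_k$ all these polynomials have simple roots. We assume that this is so.

Consider one of the points $a_j$, with coordinate $z$; what we say applies also to $\bar f$ at $0$. Let $\eta_i$ be the roots of $f$ and put $f_\eta=\partial_\eta f$. For $Q$ of degree $<n$, we claim that
\[
f+Q\mbox{ has the type of }f\iff\ord\frac{Q(\eta_i)}{f_\eta(\eta_i)}\geqslant-1\mbox{ for all }i. \tag{4.1}
\]
If $\eta_i$ belongs to the factor $q$, then $\ord f_\eta(\eta_i)=w_q+1$, because $b_{q,0}$ has simple roots. The left side gives $\ord Q(\eta_i)\geqslant\ord_qQ\geqslant w_q$, hence the right side. Conversely, if the right side holds, Lagrange's formula writes $Q$ as a sum of terms $x_if/(\eta-\eta_i)$ with $\ord x_i\geqslant-1$, and adding such terms preserves (1.3).

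Let $(\phi,Q)=\sum_i\phi(\eta_i)Q(\eta_i)/f_\eta(\eta_i)$. This is the coefficient of $\eta^{n-1}$ in the remainder of $\phi Q$ modulo $f$, so it is a perfect $\cO$-bilinear form on $\cO[\eta]/(f)$. On each branch of $f=0$, the forms with at most a simple pole and the functions of positive order are each other's annihilators under the residue. So, for the local pairing $\mathrm{Res}\,(\phi,Q)\,dz$, the $Q$ in (4.1) and the $\phi$ with $\ord\phi(\eta_i)>0$ for all $i$ are each other's annihilators.

Let $\Lambda$ and $\Phi$ be the sets of elements of $\cO[\eta]/(f)$ which satisfy these respective conditions at all the $a_j$. Let $U$ be the $R[t]$-span of $1,\eta,\dots,\eta^{n-1}$, and $U^\vee$ that of the dual basis. For $M$ large we have $h^MU\subset\Lambda\subset h^{-M}U$ and $h^MU^\vee\subset\Phi\subset h^{-M}U^\vee$. The sum of the residues at the $a_j$ is a perfect pairing between the free $R$-modules
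\[
h^{-M}U/h^MU\qquad\mbox{and}\qquad h^{-M}U^\vee/h^MU^\vee,
\]
and its reduction is the residue at $0$. The images of $\Lambda$ and $\Phi$ are the intersections of these modules with two $E$-subspaces which are each other's annihilators. As $R$ is a valuation ring they are direct summands, and so their reductions are also each other's annihilators.

If $\phi\in\Phi$, the non-leading coefficients of the characteristic polynomial of multiplication by $\phi$ lie in $\cO$ and vanish at every $a_j$. So they lie in $hR[t]$, and $\bar\phi$ has positive order at all roots of $\bar f$. Now let $\bar f+Q_0$ have type $\Theta_0$, and take $M$ so large that $t^{rM}Q_0$ has no poles. By (4.1), $Q_0$ annihilates $\bar\Phi$. Hence $Q_0=\bar Q$ with $Q\in\Lambda$, and $f+Q$ is the required polynomial. $\Box$\vs

\noindent {\bf Theorem 2} (unfolding): {\it For an irregular type $\Theta_0$ of rank $n$ over $K$ at $0$, the following are equivalent:
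\begin{enumerate}
\item Some system of type $\Theta_0$ is the limit of an admissible system.
\item Every system of type $\Theta_0$ over $K[t,t^{-1}]$ is the limit of an admissible system.
\item The polynomial $\prod_{q\in\Theta_0}(\eta-q')$ is the limit of an admissible polynomial.
\end{enumerate}}

\noindent {\it Proof:} Clearly ii) implies i), and i) implies iii) by theorem 1 and proposition 4. Assume iii).\vs

\noindent {\bf Step 1:} {\it Every monic operator $L_0$ of type $\Theta_0$ over $K[t,t^{-1}]$ is the limit of an admissible operator.} As in step 1 of the previous section, we may replace $E$ by $E^*$, this time with the valuation $v^*$ itself. Its residue field is an ultraproduct of algebraically closed fields of characteristic $p$. So $\nu(L_0)$ is defined, and it has type $\Theta_0$ by the proof of proposition 2 a). By proposition 4, $\nu(L_0)=\bar f$ with $f$ admissible.

Choose $N$ and $d$ such that $h^Nf$ and $t^{rN}L_0$ have polynomial coefficients of degree at most $d$. By part a) of the lemma, for almost all $p$ the fibre of $\Nrd$ over $(h^Nf)^p$ is finite and flat over the valuation ring of $E_p$. The operator $t^{rN}L_0$ is a point of its closed fibre. Since $E_p$ is algebraically closed, this point lifts to a section. We obtain a monic $L$ over $\cO$ with $\bar L=L_0$ and $\nu(L)=f$. It is admissible by proposition 2 a).\vs

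\noindent {\bf Step 2:} {\it Passage to systems.} Let $\mathcal L\subset M_n(K[t,t^{-1}])$ be the set of limits of admissible systems. It is stable under adding polynomial scalar matrices. It is $t$-adically open, because adding to an admissible matrix an element of $h^MM_n(R[t])$, with $M$ large, preserves its types. It is also stable under the gauge transformations $G[A]=GAG^{-1}+G'G^{-1}$ with $G\in GL_n(K[t,t^{-1}])$, because this group is generated by elementary and diagonal matrices, and these lift to $GL_n(\cO)$.

Let $A_0$ have type $\Theta_0$. By proposition 1 there is $G\in GL_n(K((t)))$ such that $G[A_0]$ is the companion matrix of an operator over $K[t,t^{-1}]$. This matrix lies in $\mathcal L$ by step 1. Write $G=cG_1$, where $c\in1+tK[[t]]$ and $\det G_1$ is a monomial. Then $G_1$ is a product of elementary matrices and a diagonal matrix of monomials, so it can be approximated by some $G_2\in GL_n(K[t,t^{-1}])$. Approximate $c'/c$ by a polynomial $b$. Then $G_2[A_0]+b$ is close to $G[A_0]$. So it lies in $\mathcal L$, and therefore so does $A_0$. $\Box$\vs

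\noindent {\bf 5. Confluence and singularities of plane curves}\vs

In this section $E$ is the field of convergent complex Puiseux series. Let $\Theta$ be a type at $a$ whose exponential factors are distinct, and let $N\geqslant1$ be an integer bounding the pole orders of their derivatives. If $f$ has type $\Theta$, the substitution $y=z^N\eta$ turns $f=0$ into a reduced curve, finite over the $z$-line. The orders of contact between its roots are the numbers $N+\ord(q_i'-q_k')$, and Galois conjugation permutes the roots as it permutes the $q_i$. So the equisingularity types of its singular points on the line $z=0$ depend only on $\Theta$ and $N$. We denote by $\Sp_N(\Theta)$ the union, with multiplicities, of their spectra in the sense of \cite{St}.\vs

\noindent {\bf Corollary} (semicontinuity of the spectrum): {\it Let a system over $\cO$ have type $\Theta_j$ at $a_j$ and a limit of type $\Theta_0$, where each of these types has distinct exponential factors. Let $N_j\geqslant1$ be integers bounding the pole orders of the $q'$, $q\in\Theta_j$, and put $N=\sum N_j$. Then, for every interval $I=(x,x+1]$,
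\[
\#\big(\Sp_N(\Theta_0)\cap I\big)\ \geqslant\ \sum_{j=1}^r\#\big(\Sp_{N_j}(\Theta_j)\cap I\big).
\]}

\noindent {\it Proof:} Take $f$ as in theorem 1, and put $H=\prod(t-a_j)^{N_j}$ and $P=H^nf(t,y/H)$. The coefficients of $P$ lie in $\cO$ and have no poles, so $P\in R[t][y]$. After a ramification in $s$, the equation $P=0$ defines a holomorphic family of plane curves. Its singular points on $t=0$ for $s=0$ give $\Sp_N(\Theta_0)$, and those on $t=a_j(s)$ for small $s\neq0$ give $\Sp_{N_j}(\Theta_j)$. By J. Steenbrink's theorem \cite{St}, an isolated hypersurface singularity has at least as many spectral numbers in $I$ as all the nearby singular points on one fibre of a deformation together. We apply this at each point of the special curve on $t=0$. $\Box$\vs

\noindent {\it Remark:} Conversely, every deformation of a plane curve singularity arises in this way. Up to terms of high order, such a deformation is given by a monic $P\in R[t][y]$ with $\bar P$ reduced. Let the $a_j$ include the abscissae of all its singular points which tend to the line $t=0$. For $N$ large, the types of $f=h^{-nN}P(t,h^N\eta)$ and of $\bar f$ have distinct exponential factors. Like any polynomial, $f$ has at each $a_j$ a scheme with all $m_\alpha=1$. Theorem 1 then gives a family of differential equations with the same types and the same limit type.\vs

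We end with an example. It shows that the possibility of a confluence depends on the continuous parameters of the limit type, so that inequalities between discrete invariants cannot decide it.\vs

\noindent {\bf Proposition 5:} {\it Consider systems of rank $4$ with three regular singular points, at two of which the formal monodromy is semisimple with two double eigenvalues. The type $\{c_1/t,\dots,c_4/t\}$ occurs as a limit of such systems if and only if $c_1+c_2=c_3+c_4$ for some ordering of the $c_i$.}\vs

\noindent {\it Proof:} Suppose the type occurs. Take $f$ as in theorem 1, and put $P=h^4f(t,y/h)\in R[t][y]$. The form of lowest degree of $\bar P$ at the origin is $\prod(y+c_it)$. The schemes at the two special points $a_1,a_2$ say that $P(a_j,y)=B_j(y)^2$, where $B_j$ is monic of degree two and divides $\partial_tP(a_j,y)$.

Put $g=(t-a_1)(t-a_2)$, and let $Q(t,y)$ be the polynomial of degree at most one in $t$ with $Q(a_j,y)=B_j$. Then $P\equiv Q^2$ modulo $g$. Comparing the coefficients of $y^3$ and $y^2$ shows that $Q\in R[t][y]$. The quotient $(P-Q^2)/g$ is divisible by $B_j$ at $t=a_j$, so dividing it by $Q$ we get
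\[
P=Q^2+gQP_1+g^2P_2,\qquad P_1,P_2\in R[t][y].
\]
We have $\bar g=t^2$ and $\bar Q(0,y)=y^2$, so $\bar Q=y^2+\beta ty+\delta t$. Since $\bar P$ has multiplicity four, $\delta=0$. The lowest form of $\bar P$ is then a product of two forms $y^2+\beta ty+\mathrm{const}\cdot t^2$. Hence $c_1+c_2=c_3+c_4=\beta$ for some ordering.

Conversely, assume this relation. Take $a_1=s$, $a_2=-s$, $a_3=0$, and
\[
Q=y^2+\beta ty+\tfrac14(\beta^2-1)s^2,\qquad P=(Q+c_1c_2\,g)(Q+c_3c_4\,g).
\]
The polynomial $f=h^{-4}P(t,h\eta)$ has trivial irregular type at the three points, and its limit has type $\{c_i/t\}$. At $a_1$ and $a_2$ it has a scheme $(0,\lambda,2),(0,\mu,2)$ with $\lambda-\mu=1/(2s)$, which is the scheme of a semisimple formal monodromy with two double eigenvalues. Theorem 1 and proposition 1 c) give the required family. $\Box$\vs

\end{document}
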